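\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\numberwithin{equation}{section}
\newtheorem{lm}{Lemma}[section]
\newtheorem{thm}[lm]{Theorem}
\newtheorem{prop}[lm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[lm]{Definition}
\newtheorem{rmq}[lm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title[Sharp regularity for the global trace formula]{The sharp regularity threshold for the global trace formula for Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
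Among the Denjoy--Carleman classes $\CC^A$ that contain a non-analytic Gevrey class, we determine those in which the Dyatlov--Zworski trace formula holds for every Anosov flow. The condition is $\log A_m=o(m^2)$. In all the other classes the formula fails for some volume-preserving flows in dimension $3$, so the conjecture of Dyatlov and Zworski is false. In the critical classes $A_m=e^{m^2/\kappa}$ the formula holds after an explicit time, which is optimal up to an absolute factor.
\end{abstract}

\maketitle

\section*{Introduction}

Two discrete sets of data come with a $\CC^\infty$ Anosov flow: its periodic orbits and its Ruelle resonances. The resonances are the eigenvalues of the generator on spaces of anisotropic distributions \cite{BL,FS}. They are also the zeros of the dynamical determinant, an entire function built from the periodic orbits \cite{GLP,DZ,DG}. Dyatlov and Zworski \cite{DZ} proposed a more direct relation, the identity of distributions on $\R_+^*$
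\begin{equation}\label{eqintro}
\sum_{\lambda\textup{ resonance}}e^{\lambda t}=\sum_\gamma\frac{T_\gamma^\#}{|\det(I-\mathcal P_\gamma)|}\,\delta_{T_\gamma}.
\end{equation}
The notation is recalled in \S\ref{secsett}.

For real-analytic flows, \eqref{eqintro} is a consequence of the work of Rugh and Fried \cite{Rugh,Fried}. For smooth flows, a local version is due to Jin and Zworski \cite{JZ}. The most general result on \eqref{eqintro} known to us is that of J\'ez\'equel \cite{J2}. It covers flows whose derivatives of order $m$ grow at most like $\exp(m^\upsilon/\kappa)$ with $\upsilon<2$. Appendix E of \cite{J2} shows that the spaces used there cannot go much further, but does not decide whether the formula itself survives. Later work has sharpened the bounds on the determinant and on the number of resonances in the smaller Gevrey classes \cite{GBJ,J4}. In the other direction, a discrete-time version of \eqref{eqintro} fails for some smooth weights on horseshoes \cite{J1}, and related examples exist for Axiom A flows \cite{JT}. These systems are not Anosov, and we know of no earlier counterexample to \eqref{eqintro}.

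We find here the exact amount of regularity that \eqref{eqintro} requires (Theorem~\ref{thmmain}). The formula holds as soon as the derivatives of order $m$ grow like $\exp(o(m^2))$, and it fails in each Denjoy--Carleman class beyond this range. The failure is not only a matter of convergence. We give flows for which the left-hand side of \eqref{eqintro} converges absolutely and exceeds the right-hand side by a Dirac mass (Theorem~\ref{thmcounter}).

The positive results come from one estimate on the dynamical determinant (Theorem~\ref{thmdet}). As in \cite{Rugh,J4}, we remove the flow direction by passing to a section. Instead of a Markov partition we use a return map that stops at random, which counts each periodic orbit with exactly the right weight. We then apply the decomposition of Baladi and Tsujii \cite{BT} into a triangular part and a trace class part, used in the ultradifferentiable setting in \cite{J3}. The spaces are defined by an escape function, as in \cite{FRS}. Their order is finite, and is chosen according to the point where the determinant is evaluated.

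The counterexamples start, like those of \cite{J1}, from weights on a horseshoe with explicit zeta functions of renewal type (see also \cite{PP}). There are two new steps. We spread the weights over exponentially many cylinders, which brings the regularity down to the threshold. We then turn the weights into Anosov flows without potential. This is done once with the Blaschke maps of Slipantschuk, Bandtlow and Just \cite{SBJ}, and once with a polynomial inequality, in the spirit of the potential-theoretic lower bounds of Bandtlow and Naud \cite{BN}.

The text is organized as follows.

In \S\ref{secsett} we fix the notation and state the results. In \S\ref{secDC} we collect what we need on ultradifferentiable functions and oscillatory integrals.

In \S\ref{secsection} we write the dynamical determinant in terms of a transfer operator on a section. We bound it in \S\ref{secgrowth}, and deduce the trace formula in \S\ref{sectrace}.

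In \S\ref{secce1} we build weights on a horseshoe, and in \S\ref{secce2} we obtain the counterexamples from them.

Appendix~\ref{appconverse} shows that the trace formula in turn restricts the growth of the determinant.

\section{Settings and statement of results}\label{secsett}

Let $(\phi^t)_{t\in\R}$ be a smooth Anosov flow on a closed manifold $M$ of dimension $d+1\geq3$. We write $V$ for its generator and $TM=E^u\oplus E^s\oplus\R V$ for its splitting. We call $\chi>0$ a \emph{hyperbolicity rate} if
\[
\|D\phi^t|_{E^s}\|+\|D\phi^{-t}|_{E^u}\|\leq Ce^{-\chi t}\quad\textup{for all }t\geq0.
\]
Let $g:M\to\C$ be a smooth potential. A periodic orbit $\gamma$, not necessarily primitive, has a length $T_\gamma$, a primitive length $T^\#_\gamma$ and a linearized Poincar\'e map $\mathcal P_\gamma$. Set
\begin{equation}\label{eqdefdet}
c_\gamma=\frac{T_\gamma^\#e^{\int_\gamma g}}{|\det(I-\mathcal P_\gamma)|},\qquad d_g(z)=\exp\Big(-\sum_\gamma\frac{c_\gamma}{T_\gamma}e^{-zT_\gamma}\Big).
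\end{equation}
The number of periodic orbits grows at most exponentially with the length, so the series converges absolutely for large $\Re z$. The only fact about resonances that we use is the following one, quoted in this form in \cite[Theorem 1.4]{J2}.

\begin{thm}[\cite{GLP,DZ,DG}]\label{thmzeros}
The function $d_g$ has an entire continuation. Its zeros, counted with multiplicity, are the Ruelle resonances of $V+g$.
\end{thm}

Sums over $\lambda$ will always run over the resonances, repeated according to multiplicity. For a test function $h$ we write $\hat h(z)=\int h(t)e^{zt}\dd t$.

\begin{df}[Trace formula]
The trace formula \emph{holds on} an open interval $I\subseteq\R_+^*$ if, for every $h\in\CC_c^\infty(I)$,
\begin{equation}\label{eqtf}
\sum_\lambda|\hat h(\lambda)|<+\infty\quad\textup{and}\quad\sum_\lambda\hat h(\lambda)=\sum_\gamma c_\gamma h(T_\gamma).
\end{equation}
\end{df}

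\begin{df}[Admissible sequence]
A sequence $A=(A_m)_{m\in\N}$ is \emph{admissible} if it is non-decreasing and logarithmically convex, $A_0=1$, and $\inf_mA_m/(m!)^\varsigma>0$ for some $\varsigma>0$. We then set
\[
\sigma(A)=\limsup_{m\to+\infty}\frac{\log A_m}{m^2}\in[0,+\infty].
\]
A function $f$ is $\CC^A$ if on each compact set we have $|\partial^\alpha f|\leq C^{|\alpha|+1}|\alpha|!A_{|\alpha|}$ for some $C$ and all $\alpha$. A flow is $\CC^A$ if $(x,t)\mapsto\phi^t(x)$ is $\CC^A$ in the charts of a $\CC^A$ atlas.
\end{df}

The class $\CC^{\kappa,\upsilon}$ of \cite{J2} corresponds to $A_m=\exp(m^\upsilon/\kappa)$. Here is our main result.

\begin{thm}\label{thmmain}
For an admissible sequence $A$, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $\log A_m=o(m^2)$;
\item the trace formula holds on $\R_+^*$ whenever $M$, $(\phi^t)_{t\in\R}$ and $g$ are $\CC^A$;
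\item the trace formula with $g=0$ holds on $\R_+^*$ for all volume-preserving $\CC^A$ Anosov flows in dimension $3$.
\end{enumerate}
\end{thm}

The implication (i) $\Rightarrow$ (ii) contains \cite[Corollary 1.8]{J2}. It also covers larger classes, such as those with $\log A_m=m^2/\log m$ for large $m$. It is the case $\sigma(A)=0$ of the next statement.

\begin{thm}\label{thmtime}
Assume that $M$, $(\phi^t)_{t\in\R}$ and $g$ are $\CC^A$, with $A$ admissible and $\sigma(A)<+\infty$. Let $\chi$ be a hyperbolicity rate and set
\[
t_*=\frac{2d\,\sigma(A)}{\chi}.
\]
Then the trace formula holds on $]t_*,+\infty[$. Moreover, for all $t>t_*$ and $\epsilon>0$,
\begin{equation}\label{eqcount}
\sum_\lambda\frac{e^{t\Re\lambda}}{(1+|\lambda|)^{d+1+\epsilon}}<+\infty.
\end{equation}
\end{thm}

For $\CC^{\kappa,2}$ data this gives $t_*=2d/(\kappa\chi)$. The following examples show what can happen before that time.

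\begin{thm}\label{thmcounter}
There is an absolute constant $c_0>0$ with the following property. Let $D,q\geq1$ be integers and $\kappa=c_0D/q$. There is a volume-preserving $\CC^{\kappa,2}$ Anosov flow in dimension $2D+3$, with hyperbolicity rate $\frac12$, and there is $b>0$, such that for $g=0$ and all $h\in\CC^\infty_c(\R_+^*)$,
\[
\sum_\lambda|\hat h(\lambda)|<+\infty\quad\textup{and}\quad\sum_\lambda\hat h(\lambda)=\sum_\gamma c_\gamma h(T_\gamma)+b\,h(q).
\]
\end{thm}

For these flows $t_*\leq16q/c_0$. The time $t_*$ is therefore optimal up to an absolute factor. Every class $\CC^{\kappa,\upsilon}$ with $\upsilon\geq2$ contains one of these flows. Hence, by Lidskii's theorem, no Hilbert space with all the properties listed in \cite[Theorem 1.7]{J2} exists in general for $\upsilon\geq2$.

Theorem~\ref{thmtime} will be deduced from the following bound.

\begin{thm}\label{thmdet}
Assume that $M$, $(\phi^t)_{t\in\R}$ and $g$ are $\CC^A$, with $A$ admissible. Let $\chi$ be a hyperbolicity rate and $0<\chi_0<\chi$. There is $C\geq1$ such that, for all integers $s\geq C$,
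\[
\log|d_g(z)|\leq Cs\Big(|z|+sA_{s+2d+1}^{1/s}\Big)^d\quad\textup{when }\Re z>-\frac{\chi_0s}2.
\]
\end{thm}

For Gevrey data, $A_m=(m!)^\varsigma$, we get $\log|d_g(z)|\leq C(1+|z|)^{1+(1+\varsigma)d}$. This is the bound of \cite[Theorem 2]{J4}, without the logarithm that appears there when the exponent is an integer.

\begin{rmq}
We work only with the determinant. Unlike \cite{J2}, we do not produce a single Hilbert space on which $V+g$ has discrete spectrum. In dimension $3$, our proof does not tell which of the two conditions in \eqref{eqtf} fails. All our counterexamples are suspensions, and we make no claim about smooth geodesic flows.
\end{rmq}

\section{Denjoy--Carleman classes and oscillatory integrals}\label{secDC}

Let $A$ be admissible. The class $\CC^A$ is stable under products and composition, and the implicit function theorem holds in it \cite{KMR,Kom}. It contains the Gevrey functions of order $1+\varsigma$, hence cutoffs and partitions of unity. From now on, $C$ denotes a constant that may change from line to line.

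\begin{lm}\label{lmphase}
Let $a$ be a $\CC^A$ function on $\R^d$ supported in a compact set $K$, and let $C_0,\delta>0$. There is $C$, depending on $a$ only through its $\CC^A$ bounds, with the following property. Let $N>0$, and let $\Phi$ be a smooth complex-valued function near $K$ such that
\[
|\nabla\Phi|\geq\delta N\quad\textup{and}\quad|\partial^\alpha\nabla\Phi|\leq NC_0^{|\alpha|+1}|\alpha|!A_{|\alpha|+1}\quad\textup{on }K\textup{ for all }\alpha.
\]
Then for all $n\geq1$,
\[
\Big|\int e^{\Phi}a\dd x\Big|\leq C^nn^nA_{n+1}N^{-n}\sup_Ke^{\Re\Phi}.
\]
\end{lm}

\begin{proof}
Put $v=\nabla\Phi/N$ and $Lf=\operatorname{div}\big(f\,\bar v/(v\cdot\bar v)\big)$. Integration by parts gives $\int e^\Phi a=(-N)^{-n}\int e^\Phi L^na$.

Fix $x\in K$. The number $L^na(x)$ depends only on the $n$-jets of $a$, $v$ and $\bar v$ at $x$. We may therefore replace these three functions by their Taylor polynomials of order $n$.

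Let $R=(A_{n+1}/A_1)^{1/n}$. Logarithmic convexity gives $A_m\leq A_{m+1}\leq A_1R^m$ for $0\leq m\leq n$. Hence, for small $\epsilon$, the three polynomials differ from their values at $x$ by at most $C\epsilon$ on the complex polydisc with center $x$ and radius $\epsilon/R$. Here $C$ does not depend on $n$. Fix $\epsilon$ so small that the polynomial replacing $v\cdot\bar v$ has modulus at least $\delta^2/2$ there. Cauchy's estimate, applied on $n$ nested polydiscs with gaps $\epsilon/(nR)$, gives $|L^na(x)|\leq(CnR)^n$. Finally, $R^n\leq A_{n+1}$.
\end{proof}

Write $\T^d=\R^d/2\pi\Z^d$ and $e_k(x)=(2\pi)^{-d/2}e^{ik\cdot x}$. The next lemma is the Atiyah--Bott formula for the flat trace.

\begin{lm}\label{lmflat}
Let $U\subseteq\T^d$ be open, $a\in\CC^\infty_c(U)$, and let $F:U\to\T^d$ be smooth with non-degenerate fixed points. Then
\[
\lim_{\epsilon\to0}\sum_{k\in\Z^d}e^{-\epsilon|k|^2}\langle a\,(e_k\circ F),e_k\rangle_{L^2}=\sum_{F(x)=x}\frac{a(x)}{|\det(I-D_xF)|}.
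\]
\end{lm}

\begin{proof}
The sum on the left is $\int a(x)H_\epsilon(F(x)-x)\dd x$, where $H_\epsilon$ is the heat kernel of the torus. Away from the fixed points the integrand tends to $0$ uniformly. Near each of them, take $F(x)-x$ as a new variable.
\end{proof}

\section{Transfer operator on a section}\label{secsection}

In this section and the next we assume the hypotheses of Theorem~\ref{thmdet}. We fix $\chi_1,\chi_2$ with $\chi_0<\chi_1<\chi_2<\chi$.

\subsection{A return map that stops at random}

The following construction is classical, see \cite{BW}.

\begin{lm}\label{lmsection}
There are finitely many disjoint compact $\CC^A$ discs of dimension $d$ transverse to $V$, a $\CC^A$ function $\rho$ with values in $[0,1]$ and compact support in the union $\Sigma$ of their interiors, and $0<T_-<T_+$, such that:
\begin{enumerate}[label=(\roman*)]
\item two successive passages of an orbit through $\overline\Sigma$ are at least $T_-$ apart;
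\item every orbit meets $\{\rho=1\}$ at some time in $]0,T_+[$.
\end{enumerate}
\end{lm}

\begin{proof}
Choose small compact transverse discs $D_1,\dots,D_n$ in coordinate hyperplanes, and compact subsets $D_i'$ of their interiors, such that the sets $\phi^{[-1,1]}(D'_i)$ cover $M$. Choose $\epsilon>0$ such that the flow embeds each $D_i\times[-\epsilon,\epsilon]$ in $M$.

We treat the $D_i$ one after the other. Let $Y$ be the union of the discs produced before step $i$. It is compact, and it meets each compact orbit segment in a finite set. So for $x\in D'_i$ there are a closed ball $B_x\subseteq D_i$ centered at $x$ and an open interval of times $t\in\,]-\epsilon,\epsilon[$ for which $\phi^t(B_x)\cap Y=\emptyset$. Cover $D_i'$ by finitely many of the balls of half the radius. Add the corresponding discs $\phi^{t_x}(B_x)$, with the times $t_x$ chosen distinct in those intervals.

At the end, take $\rho=1$ on the images of the half balls. This gives (ii), and (i) follows from compactness and transversality.
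\end{proof}

We identify each disc with a ball in $\T^d$. Let
\[
\mathcal T=\{(x,t)\in\Sigma\times\R_+^*:\phi^t(x)\in\Sigma\}.
\]
Locally, $\mathcal T$ is the graph of a $\CC^A$ function of $x$. On $\mathcal T$ we define
\[
p(x,t)=\rho(\phi^t(x))\prod_{\substack{0<t'<t\\ \phi^{t'}(x)\in\Sigma}}\big(1-\rho(\phi^{t'}(x))\big).
\]
If an orbit stops with probability $\rho$ at each crossing of $\Sigma$, then $p(x,t)$ is the probability that it first stops at time $t$. The function $p$ vanishes for $t\geq T_+$. It is $\CC^A$, because only crossings of the compact set $\supp\rho\subseteq\Sigma$ matter, and these persist under perturbation of $(x,t)$.

Choose real $\CC^A$ functions $(\theta_i)_{i\in\mathcal I}$, finite in number, with small compact supports in $\Sigma$ and with $\sum\theta_i^2=1$ on $\supp\rho$. For $i,j\in\mathcal I$, the function
\[
(x,t)\mapsto\theta_i(x)\,\theta_j(\phi^t(x))\,p(x,t)\exp\Big(\int_0^tg(\phi^{t'}(x))\dd t'\Big)
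\]
is $\CC^A$ and compactly supported in $\mathcal T$. We cut these functions by a partition of unity into finitely many pieces with small supports, which we call \emph{branches}. A branch $\beta$ thus consists of:
\begin{itemize}
\item two indices $i(\beta)$ and $j(\beta)$;
\item a $\CC^A$ amplitude $a_\beta$ with compact support $K_\beta\subseteq\supp\theta_{i(\beta)}$;
\item a $\CC^A$ time $\tau_\beta$ and a diffeomorphism $F_\beta(x)=\phi^{\tau_\beta(x)}(x)$, both defined near $K_\beta$, with $F_\beta(K_\beta)\subseteq\supp\theta_{j(\beta)}$.
\end{itemize}
Put $t_\beta=\max_{K_\beta}\tau_\beta\in[T_-,T_+]$. The size of the supports is fixed in Lemma~\ref{lmescape}.

For $z\in\C$, define an operator on $L^2(\T^d)^{\mathcal I}$ by $\M_z=\sum_\beta\M_z^\beta$, where $\M_z^\beta u$ has only one non-zero component,
\[
(\M_z^\beta u)_{i(\beta)}=a_\beta\,e^{-z\tau_\beta}\,(u_{j(\beta)}\circ F_\beta).
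\]
Let $(e_{i,k})_{i\in\mathcal I,k\in\Z^d}$ be the Fourier basis of this space, and set
\[
\tr^\flat\M_z^n=\lim_{\epsilon\to0}\sum_{i,k}e^{-\epsilon|k|^2}\langle\M_z^ne_{i,k},e_{i,k}\rangle_{L^2}.
\]

\begin{lm}\label{lmorbits}
These limits exist. There is $x_0>0$ such that, for $\Re z\geq x_0$,
\[
\sum_{n\geq1}\frac{2^n}n|\tr^\flat\M_z^n|<+\infty\quad\textup{and}\quad d_g(z)=\exp\Big(-\sum_{n\geq1}\frac1n\tr^\flat\M_z^n\Big).
\]
\end{lm}

\begin{proof}
Apply Lemma~\ref{lmflat} to each composition of $n$ branches, and use $\sum\theta_i^2=1$. We find that $\tr^\flat\M_z^n$ is a sum over \emph{cycles} $(y_0,t_1,\dots,t_n)$, where $t_l>0$, $y_l=\phi^{t_l}(y_{l-1})\in\Sigma$ and $y_n=y_0$. Such a cycle runs along a periodic orbit $\gamma$ of length $\sum t_l$, and contributes
\[
\frac{e^{-zT_\gamma+\int_\gamma g}}{|\det(I-\mathcal P_\gamma)|}\prod_{l=1}^np(y_{l-1},t_l).
\]
Let $w_n(\gamma)\geq0$ be the sum of the products $\prod p$ over the cycles of $n$ steps along $\gamma$. We claim that
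\begin{equation}\label{eqproba}
\sum_{n\geq1}\frac{w_n(\gamma)}n=\frac{T_\gamma^\#}{T_\gamma}.
\end{equation}
Since $w_n(\gamma)=0$ for $n>T_\gamma/T_-$, both assertions follow from the claim.

Parametrize $\gamma$ by $\R/T_\gamma\Z$, and let $E$ be the finite set of times at which it lies in $\Sigma$. Form a random subset $E'$ by keeping each element of $E$ independently, with probability given by $\rho$. By Lemma~\ref{lmsection}(ii), $E'$ is almost surely non-empty.

A subset with $n$ elements, one of which is marked, determines a cycle of $n$ steps. The product $\prod p$ for this cycle is the probability of the subset. Each cycle comes from exactly $T_\gamma/T_\gamma^\#$ marked subsets, which differ by multiples of $T_\gamma^\#$. Hence $w_n(\gamma)=n\,\mathbb P(\#E'=n)\,T^\#_\gamma/T_\gamma$, which gives \eqref{eqproba}.
\end{proof}

\subsection{Escape function}

We identify $T_x^*\Sigma$ with the space of covectors at $x$ that vanish on $V$. The transpose $D_xF_\beta^{\textup{tr}}$ is then induced by the transpose of $D_x\phi^{\tau_\beta(x)}$. Write such a covector as $\xi=\xi_++\xi_-$, where $\xi_+$ vanishes on $E^s$ and $\xi_-$ on $E^u$.

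Put on $E^s$ the continuous norm $\int_0^\infty e^{\chi_2t}|D\phi^tv|\dd t$, and on $E^u$ the analogous norm with $\phi^{-t}$. With the dual norms, set $Q_x(\xi)=\|\xi_+\|-\|\xi_-\|$. If $y=\phi^t(x)$, $\eta\in T^*_y\Sigma$ and $\xi=(D_x\phi^t)^{\textup{tr}}\eta$, we have
\[
\|\xi_+\|\geq e^{\chi_2t}\|\eta_+\|\quad\textup{and}\quad\|\xi_-\|\leq e^{-\chi_2t}\|\eta_-\|.
\]
Therefore, for some $c>0$, all $t\in[T_-,T_+]$ and both signs,
\begin{equation}\label{eqlyap}
Q_x(\xi)\geq e^{\pm\chi_1t}Q_y(\eta)+2c|\eta|.
\end{equation}
Here $|\cdot|$ is the Euclidean norm in the coordinates of the discs. For each $i\in\mathcal I$, pick $x_i\in\supp\theta_i$ and let $Q_i=Q_{x_i}$, seen as a function on $\R^d$. Finally, let
\[
\Psi(y)=\sgn(y)\log\max(1,|y|).
\]

\begin{lm}\label{lmescape}
If the supports of the $\theta_i$ and of the branches are small enough, there are $\delta>0$ and $R_0\geq1$ with the following property. Let $\beta$ be a branch and $x\in K_\beta$. Let $\xi,\eta\in\R^d$ satisfy
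\[
\max(|\xi|,|\eta|)\geq R_0\quad\textup{and}\quad|\xi-D_xF_\beta^{\textup{tr}}\eta|\leq\delta\max(|\xi|,|\eta|).
\]
Then $\Psi(Q_{i(\beta)}(\xi))\geq\Psi(Q_{j(\beta)}(\eta))+\chi_1t_\beta$.
\end{lm}

\begin{proof}
Put $y=Q_{j(\beta)}(\eta)$, $y'=Q_{i(\beta)}(\xi)$ and $\omega=e^{\chi_1t_\beta}$. For $\delta\leq\frac12$ we have $|\xi|\leq C|\eta|$, with $C$ independent of the partitions of unity. The function $Q$ is homogeneous, and uniformly continuous on unit covectors. So \eqref{eqlyap} gives, for small supports and small $\delta$,
\[
y'\geq\max(\omega y,\omega^{-1}y)+c|\eta|.
\]
If $y\geq1$, then $y'\geq\omega y$ and we are done. If $y'\leq-1$, then $y\leq\omega y'$ and we are done as well.

Otherwise $\Psi(y)\leq0\leq\Psi(y')$. For $R_0$ large we also have $y'-y\geq c|\eta|\geq2\omega$. Thus $y'\geq\omega$ or $y\leq-\omega$, and the conclusion holds in both cases.
\end{proof}

\section{Growth of the dynamical determinant}\label{secgrowth}

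We now prove Theorem~\ref{thmdet}. Let $s$ be a large integer, $r=(s-1)/2$ and $\Lambda\geq1$. The constants below do not depend on $s$ or $\Lambda$. We let $z$ vary in the convex open set
\[
\Omega=\{z\in\C:\Re z>-\chi_0s/2,\ |z|<\Lambda/C_1\},
\]
where $C_1\geq1$ is a large constant fixed in the proof of Lemma~\ref{lmdecomp}. For $z\in\Omega$, a change of variables gives
\begin{equation}\label{eqL2}
\|\M_z^\beta\|_{L^2\to L^2}\leq Ce^{\chi_0st_\beta/2}.
\end{equation}

Define an integer-valued weight by
\[
G(i,k)=\big\lfloor r\,\Psi(Q_i(k)/\Lambda)\big\rfloor.
\]
It satisfies
\begin{equation}\label{eqG}
|G(i,k)|\leq1+r\log\max(1,C|k|/\Lambda).
\end{equation}
Let $\h$ be the Hilbert space in which the $e_{i,k}$ form an orthogonal basis with $\|e_{i,k}\|_\h=e^{-G(i,k)}$. By \eqref{eqG}, it contains $\CC^\infty(\T^d)^{\mathcal I}$ continuously.

Fix a branch $\beta$, and write $i=i(\beta)$ and $j=j(\beta)$. The entry of $\M_z^\beta$ from $e_{j,l}$ to $e_{i,k}$ is
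\[
m_\beta(k,l)=(2\pi)^{-d}\int e^{\Phi}a_\beta\dd x,\qquad\Phi(x)=\sqrt{-1}\,\big(l\cdot F_\beta(x)-k\cdot x\big)-z\tau_\beta(x).
\]
We call this entry \emph{triangular} if $G(i,k)-G(j,l)\geq r\chi_1t_\beta-1$. A non-triangular entry is \emph{low} if $\max(|k|,|l|)<R_0\Lambda$, and \emph{high} otherwise. Keeping the entries of one kind and summing over $\beta$, we split the matrix of $\M_z$ as
\[
\M_z=\M_z^{\textup{t}}+\M_z^{\textup{l}}+\M_z^{\textup{h}}.
\]

\begin{lm}\label{lmdecomp}
There is $C_2$ such that the following holds on $\h$ for $s\geq C_2$, $\Lambda\geq C_2sA_{s+2d+1}^{1/s}$ and $z\in\Omega$:
\begin{enumerate}[label=(\roman*)]
\item $\|\M^{\textup{t}}_z\|\leq\frac12$, and all positive powers of $\M_z^{\textup{t}}$ have zero diagonal entries;
\item $\M_z^{\textup{l}}$ has rank at most $C\Lambda^d$ and norm at most $e^{Cs}$;
\item $\M_z^{\textup{h}}$ has trace norm at most $1$.
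\end{enumerate}
\end{lm}

\begin{proof}
(i) Let $P_n$ be the projection on the modes where $G=n$. For $\nu\in\Z$, the operator $\sum_nP_{n+\nu}\M_z^\beta P_n$ is an orthogonal sum of blocks. Its norm on $\h$ is thus at most $e^{-\nu}\|\M_z^\beta\|_{L^2\to L^2}$. Summing over $\nu\geq r\chi_1t_\beta-1$ and using \eqref{eqL2}, we get
\[
\|\M_z^{\textup{t}}\|\leq C\sum_\beta e^{(\chi_0s/2-\chi_1r)t_\beta}.
\]
This is at most $\frac12$ for large $s$, since $\chi_0<\chi_1$. For large $s$ we also have $r\chi_1T_-\geq2$. Then $\M^{\textup{t}}_z$ strictly increases $G$, so its powers vanish on the diagonal.

(ii) We have $\M_z^{\textup{l}}=\Pi(\M_z-\M_z^{\textup{t}})\Pi$, where $\Pi$ projects on the modes with $|k|<R_0\Lambda$. There are at most $C\Lambda^d$ such modes, and $|G|\leq Cs$ on them. The bound follows from \eqref{eqL2} and (i).

(iii) Consider a high entry and let $N=\max(|k|,|l|)$. Since the entry is not triangular, the conclusion of Lemma~\ref{lmescape} is false for $\xi=k/\Lambda$ and $\eta=l/\Lambda$. Hence $|k-D_xF_\beta^{\textup{tr}}l|>\delta N$ on $K_\beta$. As $|z|\leq N/C_1$, we get $|\nabla\Phi|\geq\delta N/2$ on $K_\beta$ once $C_1$ is large. Lemma~\ref{lmphase} with $n=s+2d$ then gives
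\[
|m_\beta(k,l)|\leq C^ss^sA_{s+2d+1}N^{-s-2d}.
\]
In the orthonormal basis of $\h$, this entry is multiplied by $e^{G(j,l)-G(i,k)}$, which is at most $C^s(N/\Lambda)^{s-1}$ by \eqref{eqG}. The trace norm is bounded by the sum of the moduli of the entries, so by
\[
C^ss^sA_{s+2d+1}\Lambda^{1-s}\sum_{\substack{(k,l)\in\Z^{2d}\\N\geq\Lambda}}N^{-2d-1}\leq C^ss^sA_{s+2d+1}\Lambda^{-s}.
\]
This is at most $1$ when $C_2$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmdet}]
Let $\Re z_1>-\chi_0s/2$, and take $\Lambda=C_3(|z_1|+sA_{s+2d+1}^{1/s})$. For a large constant $C_3$, Lemma~\ref{lmdecomp} applies and $\Omega$ contains both $z_1$ and $x_0+1$.

The sum of the three pieces is a bounded operator on $\h$ with the same matrix as $\M_z$. By continuity it agrees with $\M_z$ on smooth functions, which $\M_z$ preserves. Hence its powers have the same matrices as the powers of $\M_z$, and we denote it by $\M_z$ too.

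Write $\M_z^{\textup{c}}=\M_z^{\textup{l}}+\M_z^{\textup{h}}$. The splitting of the entries does not depend on $z$, the entries are holomorphic, and the bounds of Lemma~\ref{lmdecomp} are uniform. So
\[
\Delta(\zeta,z)=\det\big(I-\zeta(I-\zeta\M_z^{\textup{t}})^{-1}\M_z^{\textup{c}}\big)
\]
is holomorphic for $|\zeta|<2$ and $z\in\Omega$. See \cite{GGK} for Fredholm determinants and singular values.

The operator inside the determinant equals $(I-\zeta\M_z^{\textup{t}})^{-1}(I-\zeta\M_z)$. Taking the logarithmic derivative in $\zeta$, we find for small $\zeta$
\[
\Delta(\zeta,z)=\exp\Big(-\sum_{n\geq1}\frac{\zeta^n}n\tr\big(\M_z^n-(\M_z^{\textup{t}})^n\big)\Big).
\]
The operator $\M_z^n-(\M_z^{\textup{t}})^n$ is trace class, and it has the same diagonal as $\M_z^n$. This diagonal is therefore absolutely summable, and the trace equals $\tr^\flat\M_z^n$. If $\Re z>x_0$, Lemma~\ref{lmorbits} allows us to continue the identity up to $\zeta=1$, where it reads $\Delta(1,z)=d_g(z)$. Since $\Omega$ is connected, this equality holds on all of $\Omega$.

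Let $s_1\geq s_2\geq\dots$ be the singular values of $(I-\M^{\textup{t}}_{z_1})^{-1}\M_{z_1}^{\textup{c}}$, and let $\mathcal N\leq C\Lambda^d$ be the rank of $\M^{\textup{l}}_{z_1}$. By Lemma~\ref{lmdecomp}, $s_1\leq e^{Cs}$ and $\sum_{n>\mathcal N}s_n\leq2$. Hence
\[
\log|d_g(z_1)|\leq\sum_n\log(1+s_n)\leq Cs\Lambda^d.\qedhere
\]
\end{proof}

\begin{rmq}\label{rmqholo}
Replace $g$ by $\omega g$, with $\omega$ in a bounded subset of $\C$. Only the amplitudes $a_\beta$ change. They depend holomorphically on $\omega$, with fixed supports and uniform $\CC^A$ bounds. So $\Delta$ is holomorphic in $\omega$ as well, and $(z,\omega)\mapsto d_{\omega g}(z)$ is entire on $\C^2$.
\end{rmq}

\section{Proof of the trace formula}\label{sectrace}

\begin{proof}[Proof of Theorem~\ref{thmtime}]
Write $z=x+iy$ and $u=\log|d_g|$. Enlarge $x_0$ so that $\sum_\gamma|c_\gamma|e^{-x_0T_\gamma}/T_\gamma\leq1$. Then $|u|\leq1$ for $x\geq x_0$.

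For each $\epsilon>0$ we have $A_{s+2d+1}^{1/s}\leq Ce^{(\sigma(A)+\epsilon)s}$. Apply Theorem~\ref{thmdet} with $\chi_0$ close to $\chi$ and $s=2\max(-x,0)/\chi_0+O(1)$. For every $t'>t_*$ we obtain
\[
u(z)\leq C(1+|z|)^de^{t'\max(-x,0)}.
\]
Let $\mathbb D$ be the disc with center $x_0+iy_0$ and radius $R\geq1$. Since $u$ is subharmonic, its mean on $\mathbb D$ is at least $-1$. Therefore
\[
\int_{\mathbb D}|u|\leq2\int_{\mathbb D}\max(u,0)+\pi R^2\leq CR^{d+2}(1+|y_0|)^de^{t'R}.
\]
The square $[x_0-n-1,x_0-n]\times[y_0,y_0+1]$ lies in this disc for $R=n+2$. Let $t>t'$ and sum over such squares. We get
\begin{equation}\label{eqL1}
\iint_{x\leq x_0+1}|u|\,W\dd x\dd y<+\infty,\quad\textup{where }W=e^{tx}(1+y^2)^{-\frac{d+1+\epsilon}2}.
\end{equation}
This holds for all $t>t_*$ and $\epsilon>0$.

By Theorem~\ref{thmzeros}, every $\psi\in\CC_c^\infty(\C)$ satisfies
\begin{equation}\label{eqPL}
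\sum_\lambda\psi(\lambda)=\frac1{2\pi}\iint u\,\Delta\psi\dd x\dd y,
\end{equation}
where $\Delta$ is now the Laplacian. Let $\varphi(x)$ be smooth, non-negative, equal to $1$ for $x\leq x_0$ and to $0$ for $x\geq x_0+1$. Let $\tilde\varphi\in\CC_c^\infty(\C)$ be non-negative and equal to $1$ near $0$. The Laplacian of $\varphi W\tilde\varphi(\cdot/R)$ is $O(W)$, uniformly in $R\geq1$. So \eqref{eqL1}, \eqref{eqPL} and Fatou's lemma give $\sum_\lambda W(\lambda)<+\infty$. This proves \eqref{eqcount}.

Now let $h\in\CC_c^\infty(]t_*,+\infty[)$, and take $t>t_*$ below its support. Integration by parts shows that $\hat h$ and its derivatives are $O(W)$ for $x\leq x_0+1$. Hence $\sum_\lambda|\hat h(\lambda)|<+\infty$. With the same cutoffs and dominated convergence, \eqref{eqPL} extends to $\psi=\varphi\hat h$. For this function,
\[
\Delta\psi=\int h(\tau)\big(\varphi''(x)+2\tau\varphi'(x)\big)e^{\tau x}e^{i\tau y}\dd\tau.
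\]
It is supported in the strip $x_0\leq x\leq x_0+1$, where, with uniform convergence,
\[
u=-\frac12\sum_\gamma\frac1{T_\gamma}\big(c_\gamma e^{-zT_\gamma}+\overline{c_\gamma}e^{-\bar zT_\gamma}\big).
\]
For $T>0$, Fourier inversion in $y$ gives $\iint e^{-\bar zT}\Delta\psi=0$ and
\[
\frac1{2\pi}\iint e^{-zT}\Delta\psi=h(T)\int(\varphi''+2T\varphi')\dd x=-2Th(T).
\]
Thus $\sum_\lambda\hat h(\lambda)=\sum_\gamma c_\gamma h(T_\gamma)$.
\end{proof}

This proves (i) $\Rightarrow$ (ii) in Theorem~\ref{thmmain}, and (ii) $\Rightarrow$ (iii) is trivial. The remaining implication is proved in \S\ref{subsecdim3}.

\section{Counterexamples: first step}\label{secce1}

\subsection{Weights on a horseshoe}

Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and let $(x_+,x_-)$ be orthonormal coordinates on $\R^2$ along its expanding and contracting directions. Choose ten distinct vectors $(v_a^+,v_a^-)\in2\pi\Z^2$ with $|v_a^-|\leq\frac14$, indexed by $a\in\{0,\dots,9\}$. The $v_a^+$ are then more than $2$ apart. Fix once and for all a power $S_0$ of $B$ whose large eigenvalue $\mu$ satisfies $\mu\geq4+2\max|v_a^+|$.

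For $D\geq1$, let $S=S_0\times\dots\times S_0$ act on $\T^{2D}$. We use coordinates $x_\pm\in\R^D$, the alphabet $\mathcal A=\{0,\dots,9\}^D$, and the corresponding vectors $v_a^\pm\in\R^D$. Let $J=[-1,1]^D$, so that $J\times J$ embeds in $\T^{2D}$. The maps $\iota_a(x_+)=(x_++v_a^+)/\mu$ send $J$ to disjoint subsets of $\frac12J$. On $\iota_a(J)\times J$ we have
\[
S(x_+,x_-)=(\iota_a^{-1}x_+,\mu^{-1}x_--v_a^-)\in J\times\tfrac12J.
\]
By the contraction principle, the fixed points of $S^n$ whose orbit stays in $\bigcup_a\iota_a(J)\times J$ are in bijection, through their itineraries, with the $n$-periodic sequences in $\mathcal A^\N$.

For $w:\T^{2D}\to\C$, write $w_n=\prod_{l<n}w\circ S^l$ and
\[
d_{S,w}(\zeta)=\exp\Big(-\sum_{n\geq1}\frac{\zeta^n}n\sum_{S^nx=x}\frac{w_n(x)}{|\det(I-S^n)|}\Big).
\]
Since $|\det(I-S^n)|=\mu^{nD}(1-\mu^{-n})^{2D}$, we have
\begin{equation}\label{eqbm}
\frac1{|\det(I-S^n)|}=\sum_{m\geq D}b_m\mu^{-mn},\qquad b_m=\binom{m+D-1}{2D-1}.
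\end{equation}

\begin{df}[System of patterns]
A \emph{system of patterns} is a set of non-empty finite words $\pi$ in $\mathcal A$, none of which is a prefix of another, together with bounded coefficients $\epsilon_\pi\in\C$. For $\mathbf a\in\mathcal A^\N$, set $\epsilon(\mathbf a)=\epsilon_\pi$ if $\mathbf a$ begins with the pattern $\pi$, and $\epsilon(\mathbf a)=0$ if it begins with no pattern. Let $\epsilon_n(\mathbf a)$ be the product of $\epsilon$ over $\mathbf a$ and its first $n-1$ shifts. For $k\geq1$ and small $y$, set
\[
Z_k(y)=\exp\Big(-\sum_{n\geq1}\frac{y^n}n\sum_{\mathbf a\ n\textup{-periodic}}\epsilon_n(\mathbf a)^k\Big).
\]
\end{df}

\begin{lm}\label{lmrealize}
Let $A$ be admissible. Assume that a system of patterns satisfies
\begin{equation}\label{eqpattern}
|\epsilon_\pi|\,\mu^{m|\pi|}\leq CA_m^{1/2}\quad\textup{for all }\pi\textup{ and all }m\in\N.
\end{equation}
Then there is $w\in\CC^A(\T^{2D})$, real if the $\epsilon_\pi$ are real, such that for all $k\geq1$ and small $\zeta$,
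\[
d_{S,w^k}(\zeta)=\prod_{m\geq D}Z_k(\mu^{-m}\zeta)^{b_m}.
\]
\end{lm}

\begin{proof}
Let $\psi$ be a real Gevrey function of order $1+\varsigma/2$, supported in the interior of $J$ and equal to $1$ on $\frac12J$. Its derivatives of order $m$ are bounded by $C^{m+1}m!A_m^{1/2}$. For $\pi=a_1\dots a_n$, write $\iota_\pi=\iota_{a_1}\circ\dots\circ\iota_{a_n}$. Define
\[
w(x_+,x_-)=\psi(x_-)\sum_\pi\epsilon_\pi\,\psi(\iota_\pi^{-1}x_+)
\]
on $J\times J$, and $w=0$ elsewhere.

The terms have disjoint supports, because no pattern is a prefix of another. The derivatives of order $m$ of the term indexed by $\pi$ are bounded by $C^{m+1}m!A_m^{1/2}|\epsilon_\pi|\mu^{m|\pi|}$. By \eqref{eqpattern} at order $m+1$, this tends to $0$ as $|\pi|\to\infty$, so $w$ is smooth. By \eqref{eqpattern} at order $m$, it is $\CC^A$.

If $S^nx=x$ and $w_n(x)\neq0$, the orbit of $x$ stays in $\bigcup_a\iota_a(J)\times J$. Consider any periodic point with this last property, and let $\mathbf a$ be its itinerary. Its orbit lies in $\frac12J\times\frac12J$. We have $x_+\in\iota_\pi(J)$ exactly when $\mathbf a$ begins with $\pi$, and in that case $\iota_\pi^{-1}x_+=(S^{|\pi|}x)_+\in\frac12J$. So $w(x)=\epsilon(\mathbf a)$, and the formula follows from \eqref{eqbm}.
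\end{proof}

We single out two letters $\diamond$ and $*$, called \emph{markers}. The other $N=10^D-2\geq8^D$ letters are called \emph{ordinary}. In the two systems below, each ordinary letter is a pattern with coefficient $1$, and all other patterns begin with a marker. The one-letter patterns satisfy \eqref{eqpattern}, and the sequences without a marker contribute the factor $1-Ny$ to $Z_k(y)$.

\subsection{An exponential factor}

\begin{lm}\label{lmexp}
Let $D,q\geq1$ and $\kappa=D/(9q\log^2\mu)$. There is a system of patterns that satisfies \eqref{eqpattern} with $A_m=e^{m^2/\kappa}$ and such that
\[
Z_1(y)=(1-Ny)e^{y^q},\qquad Z_k(y)=(1-Ny)P_k(y)\quad\textup{for }k\geq2.
\]
Here $P_k$ is a polynomial of degree less than $qk$ with no zero in $\{|y|\leq2^{-k-2}\}$.
\end{lm}

\begin{proof}
For $j\geq1$, define $\xi_{j,1},\dots,\xi_{j,j}$ by
\[
\prod_{i=1}^j(1-\xi_{j,i}x)=\sum_{n=0}^j\frac{(-x)^n}{n!}.
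\]
The right-hand side does not vanish for $|x|\leq\frac12$, so $|\xi_{j,i}|\leq2$. Its logarithm is $-x+O(x^{j+1})$, so
\begin{equation}\label{eqxi}
\sum_i\xi_{j,i}=1\quad\textup{and}\quad\sum_i\xi_{j,i}^k=0\quad\textup{for }2\leq k\leq j.
\end{equation}
Put $c_{j,i}=-\xi_{j,i}/j!$. We will attach to each pair $(j,i)$ a word of length $L=qj$, called a \emph{loop}, whose total weight is $c_{j,i}$.

\emph{The loops.} Let $\ell=1+\lceil(\log_2L)/D\rceil$. Then $\ell\leq L$ and $N^{\ell-1}\geq L^3$. Divide the $L$ positions into $p=\lfloor L/\ell\rfloor$ consecutive \emph{blocks}. All have length $\ell$, except the last, whose length is in $[\ell,2\ell[$. A block is filled with a marker followed by a word in ordinary letters, which is empty when $L=1$. The marker is $\diamond$ for the first block and $*$ for the others.

We require that no ordinary word be used twice in the whole construction. This can be arranged by induction on $L$. Indeed, the loops of length at most $L$ have at most $L^3$ blocks altogether, while there are at least $L^3$ ordinary words of each length $\geq\ell-1$.

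\emph{The patterns.} Append $\diamond$ to the loop. To each block but the last, attach the pattern made of this block, the next block, and the marker that comes after them. To the last block, attach the pattern made of this block followed by $\diamond$. Each of these $p$ patterns receives as coefficient the same $p$th root of $c_{j,i}$. A pattern is determined by the ordinary word between its first two markers, so none is a prefix of another.

These patterns have length $|\pi|\leq3\ell$. We have $1/p\geq\ell/(qj)$ and $j!\geq(j/e)^j$. We also have $\log j\geq(\ell-2)D\log2-\log q$. Since $\log2>\frac12$, it follows that
\[
|\epsilon_\pi|\leq2(j/e)^{-\ell/q}\leq Ce^{-D\ell^2/(2q)}\leq Ce^{-D|\pi|^2/(18q)},
\]
with $C$ depending on $D$ and $q$. Maximizing over $|\pi|$ gives $|\epsilon_\pi|\mu^{m|\pi|}\leq Ce^{m^2/(2\kappa)}$, which is \eqref{eqpattern}.

\emph{The functions $Z_k$.} Let $\mathbf a$ be $n$-periodic, contain a marker, and satisfy $\epsilon_n(\mathbf a)\neq0$. Every marker of $\mathbf a$ begins a pattern. So each block is followed by the next block of the same loop, a last block is followed by $\diamond$, and each $\diamond$ begins a loop. Hence $\mathbf a$ is a shift of a periodic concatenation of loops. Conversely, for any such sequence, $\epsilon_n(\mathbf a)$ is the product of the $c_{j,i}$ over the loops in one period.

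Count the pairs made of such a sequence and one of the letters $\diamond$ in its period. We find that the sequences with $\nu$ loops per period contribute $\frac1\nu\big(\sum_{j,i}c_{j,i}^ky^{qj}\big)^\nu$ to $-\log Z_k(y)$. Therefore
\[
Z_k(y)=(1-Ny)\Big(1-\sum_{j,i}c_{j,i}^ky^{qj}\Big).
\]
By \eqref{eqxi}, the last factor is $e^{y^q}$ for $k=1$. For $k\geq2$, only the terms with $j<k$ remain. Their sum has modulus at most $2^k\sum_jj|y|^j$, which is less than $1$ when $|y|\leq2^{-k-2}$.
\end{proof}

\subsection{Many zeros}

\begin{lm}\label{lmmany}
Let $A$ be admissible with $\sigma(A)>0$, and let $D=1$. There is a real $w\in\CC^A(\T^2)$ such that $d_{S,w}$ is entire and is not of order zero.
\end{lm}

\begin{proof}
Choose $c>0$ and $m_j\to\infty$ with $A_{m_j}^{1/2}\geq e^{cm_j^2}$. Let $\ell_j$ be the largest integer with $\mu^{2\ell_j+3}\leq e^{cm_j}$. Passing to a subsequence, we may assume that the $\ell_j$ are positive and distinct. Note that $\ell_j$ is comparable to $m_j$.

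For each ordinary word $\mathsf u$ of length $\ell_j$, take the pattern $\pi={*}\mathsf u{*}\mathsf u{*}$ with coefficient $e^{-cm_j^2}$. Then
\[
\epsilon_\pi\mu^{m|\pi|}\leq e^{cm_j(m-m_j)}.
\]
This is at most $1$ for $m\leq m_j$. For $m\geq m_j$, logarithmic convexity gives $A_m^{1/2}\geq e^{cm_jm}$. So \eqref{eqpattern} holds, and we let $w$ be given by Lemma~\ref{lmrealize}.

The periodic sequences that contain a marker and have non-zero weight are the shifts of the sequences ${*}\mathsf u{*}\mathsf u\cdots$. Thus
\[
Z_1(y)=(1-8y)\prod_j\big(1-e^{-cm_j^2}y^{\ell_j+1}\big)^{8^{\ell_j}}.
\]
This product converges on $\C$, and so does the product in Lemma~\ref{lmrealize}. Hence $d_{S,w}$ is entire. It has a zero of multiplicity at least $8^{\ell_j}$ at the point $\mu\exp(cm_j^2/(\ell_j+1))$, which is at most $e^{C\ell_j}$. By Jensen's formula, it cannot have order zero.
\end{proof}

\section{Counterexamples: second step}\label{secce2}

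\subsection{A convergent series with the wrong sum}

View $\T^2$ as $\{|z_1|=|z_2|=1\}$. For $\alpha\in\C$ with $|\alpha|<1$, set
\[
B_\alpha(z_1,z_2)=\big(z_1f_\alpha(z_1)z_2,\ f_\alpha(z_1)z_2\big),\qquad f_\alpha(z)=\frac{z+\alpha}{1+\bar\alpha z}.
\]
This is a composition of two shears, hence an area-preserving diffeomorphism. It is real-analytic in $(\alpha,z_1,z_2)$, and $B_0=B$. The resonances of a single map $B_\alpha$ are computed in \cite{SBJ}. We need a version for compositions.

\begin{lm}\label{lmblaschke}
If $F=B_{\alpha_n}\circ\dots\circ B_{\alpha_1}$ has non-degenerate fixed points, then
\[
\sum_{F(y)=y}\frac1{|\det(I-D_yF)|}=1+2\Re\sum_{k\geq1}(\alpha_1\cdots\alpha_n)^k.
\]
\end{lm}

\begin{proof}
For $(j,k)\in\Z^2$, composition with $B_\alpha$ sends $z_1^jz_2^k$ to $z_1^jf_\alpha(z_1)^{j+k}z_2^{j+k}$. The function $f_\alpha$ is holomorphic in the unit disc, and $f_\alpha^{-1}=\overline{f_\alpha}$ on the circle. So the image is a combination of monomials with exponents
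\[
(j',k')=(j+l\sgn(j+k),\,j+k),\quad l\geq0.
\]
These exponents satisfy
\[
j'k'=jk+j^2+l|j+k|.
\]
Thus the product of the exponents never decreases. It increases strictly, unless $j=0$ and $(j',k')=(0,k)$. The coefficient of this last transition is $\alpha^k$ for $k\geq0$, and $\bar\alpha^{|k|}$ for $k<0$.

Let $H_m$ be the closed span in $L^2$ of the monomials with $jk\geq m$. These spaces are invariant, and composition with $B_\alpha$ is diagonal on each $H_m/H_{m+1}$. So the non-zero diagonal entries of composition with $F$ are $1$, and $(\alpha_1\cdots\alpha_n)^k$ and its conjugate for $k\geq1$. We conclude with Lemma~\ref{lmflat}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcounter}]
Take $c_0=1/(9\log^2\mu)$, and let $w\in\CC^{\kappa,2}(\T^{2D})$ be given by Lemmas~\ref{lmexp} and~\ref{lmrealize}. For small $\vartheta\in\,]0,\frac12[$, define
\[
F(x,y)=\big(Sx,B_{\vartheta w(x)}(y)\big)\quad\textup{on }\T^{2D}\times\T^2.
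\]
This is a volume-preserving $\CC^{\kappa,2}$ diffeomorphism, and it tends to $S\times B$ in the $\CC^\infty$ topology as $\vartheta\to0$. The large eigenvalue of $B$ exceeds $e^{1/2}$. So for small $\vartheta$ the map $F$ is Anosov, and its suspension with roof $1$ has hyperbolicity rate $\frac12$. We take this flow, with $g=0$. For it,
\[
\sum_\gamma c_\gamma\delta_{T_\gamma}=\sum_{n\geq1}t_n\delta_n,\qquad t_n=\sum_{F^n(x,y)=(x,y)}\frac1{|\det(I-D_{(x,y)}F^n)|}.
\]
Its determinant is $d_0(z)=d_F(e^{-z})$, where $d_F(\zeta)=\exp(-\sum_nt_n\zeta^n/n)$.

The differential of $F^n$ is block triangular, and $S^n$ has $|\det(I-S^n)|$ fixed points. Lemma~\ref{lmblaschke} therefore gives
\[
t_n=1+2\Re\sum_{k\geq1}\vartheta^{kn}\sum_{S^nx=x}\frac{w_n(x)^k}{|\det(I-S^n)|}.
\]
Write $Z_k^*(y)=\overline{Z_k(\bar y)}$. By Lemma~\ref{lmrealize}, for small $\zeta$,
\[
d_F(\zeta)=(1-\zeta)\prod_{k\geq1}\prod_{m\geq D}\big((Z_kZ_k^*)(\vartheta^k\mu^{-m}\zeta)\big)^{b_m}.
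\]
We now insert the formulas of Lemma~\ref{lmexp}. By \eqref{eqbm}, the exponential factors multiply to $e^{c\zeta^q}$ with
\[
c=\frac{2\vartheta^q}{|\det(I-S^q)|}>0.
\]
Apart from these, the pair $(k,m)$ gives at most $2qkb_m$ linear factors $1-\nu\zeta$. They satisfy $0<|\nu|\leq4N(2\vartheta)^k\mu^{-m}$. Including the factor $1-\zeta$, we obtain
\[
d_F(\zeta)=e^{c\zeta^q}\prod_\nu(1-\nu\zeta),\qquad\sum_\nu|\nu|^t<+\infty\quad\textup{for all }t>0.
\]
This formula continues $d_F$ to $\C$. By Theorem~\ref{thmzeros}, the resonances are the numbers $\log\nu+2i\pi l$ with $l\in\Z$. Taking logarithms, we also see that $\sum_\nu\nu^n=t_n$ for $n\neq q$, while $\sum_\nu\nu^q=t_q+qc$.

Let $h\in\CC_c^\infty(\R_+^*)$ be supported in $[t,+\infty[$, with $t>0$. At the resonances we have $|\hat h(\lambda)|\leq Ce^{t\Re\lambda}(1+|\lambda|)^{-2}$. Hence $\sum_\lambda|\hat h(\lambda)|\leq C\sum_\nu|\nu|^t<+\infty$. Poisson summation in $l$ then yields
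\[
\sum_\lambda\hat h(\lambda)=\sum_{n\geq1}h(n)\sum_\nu\nu^n=\sum_\gamma c_\gamma h(T_\gamma)+qc\,h(q).\qedhere
\]
\end{proof}

\subsection{Dimension three}\label{subsecdim3}

We will use twice the following consequence of the Remez inequality.

\begin{lm}\label{lmremez}
Let $p_n$ be complex polynomials with $\deg p_n\leq n$, and let $r_n>0$. Assume that $r_n|p_n(x)|^{1/n}\to0$ for all $x$ in a subset of $\R$ of positive measure. Then the convergence holds uniformly on the complex disc $\{|x|\leq1\}$.
\end{lm}

\begin{proof}
By Egorov's theorem, the convergence is uniform on a compact set $E$ of measure $|E|>0$. Choose $x_0<\dots<x_n$ in $E$ with $x_{l+1}-x_l\geq|E|/n$. Lagrange interpolation at these points gives, for $|x|\leq1$,
\[
|p_n(x)|\leq\sup_E|p_n|\sum_{l=0}^n\frac{(Cn)^n}{l!(n-l)!}\leq C^n\sup_E|p_n|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of (iii) $\Rightarrow$ (i) in Theorem~\ref{thmmain}]
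Assume that $\sigma(A)>0$, and take $D=1$.

Let $f\in\CC^A(\T^2)$. On the suspension of $S$ with roof $1$, consider the potential $g(x,t)=f(x)\varphi(t)$, where $\varphi$ is a $\CC^A$ function supported in $]0,1[$ with integral $1$. Then $d_{\omega g}(z)=d_{S,e^{\omega f}}(e^{-z})$. By Remark~\ref{rmqholo}, the function
\[
E(z,\omega)=d_{S,e^{\omega f}}(e^{-z})
\]
is entire on $\C^2$. In particular, each $d_{S,e^{\omega f}}$ is entire.

\emph{Choice of $f$.} Let $w$ be given by Lemma~\ref{lmmany}. The coefficient of $\zeta^n$ in $d_{S,w+x}(\zeta)$ is a polynomial in $x$ of degree at most $n$. An entire function $\sum a_n\zeta^n$ has order zero if and only if $n^K|a_n|^{1/n}\to0$ for every $K$. Suppose that $d_{S,w+x}$ had order zero for all $x>\sup|w|$. Then Lemma~\ref{lmremez} would give the same conclusion for $x=0$, which is false. So there is $x>\sup|w|$ such that, for the real $\CC^A$ function $f=\log(w+x)$, the function $d_{S,e^f}$ is not of order zero. We fix this $f$.

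\emph{The flows.} For real $\epsilon$ with $|\epsilon|\sup|f|<1$, the suspension of $S$ with roof $1+\epsilon f$ is a volume-preserving $\CC^A$ Anosov flow in dimension $3$. By \eqref{eqdefdet}, its determinant with zero potential is $E(z,-\epsilon z)$. Expanding $E$ in homogeneous polynomials, we get
\[
E(z,-\epsilon z)=\sum_{n\geq0}p_n(\epsilon)z^n\quad\textup{for all }(z,\epsilon)\in\C^2,\textup{ with }\deg p_n\leq n.
\]
Suppose that the trace formula holds on $\R_+^*$ for the parameter $\epsilon$. For every $\eta>0$, Proposition~\ref{propconverse} below and Cauchy's estimate give $|p_n(\epsilon)|\leq R^{-n}\exp(C_\eta e^{\eta R})$ for all $R>0$. Taking $R=(\log n)/(2\eta)$ gives $\limsup\,(\log n)|p_n(\epsilon)|^{1/n}\leq2\eta$. Hence
\begin{equation}\label{eqsmall}
(\log n)\,|p_n(\epsilon)|^{1/n}\to0.
\end{equation}

Assume that \eqref{eqsmall} holds on a set of positive measure. By Lemma~\ref{lmremez}, it then holds uniformly for complex $|\epsilon|\leq1$. For $|z|\geq1$, write
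\[
E(z,1)=\sum_np_n(-1/z)z^n.
\]
Let $\eta>0$ and let $|z|$ be large. The terms with $n\geq e^{2\eta|z|}$ have modulus at most $2^{-n}$. Each of the other terms has modulus at most $(C|z|)^{n+1}$. So $\log|E(z,1)|\leq C_\eta e^{3\eta|z|}$. Taking $z=-\log\zeta$, we find that $d_{S,e^f}$ has order zero, which is a contradiction.

The trace formula therefore fails for almost every small $\epsilon$, and (iii) is false.
\end{proof}

\appendix

\section{From the trace formula to the growth of the determinant}\label{appconverse}

The argument below adapts those of \cite[Appendices C and D]{J2}.

\begin{prop}\label{propconverse}
If the trace formula holds on $\R_+^*$, then for every $\eta>0$ there is $C_\eta$ such that $\log|d_g(z)|\leq C_\eta e^{\eta|z|}$ on $\C$.
\end{prop}

\begin{proof}
Fix $t_0>0$ smaller than $1$, than $\eta$, and than all the $T_\gamma$. Fix $x_0>0$ such that $\sum_\gamma|c_\gamma|e^{-x_0T_\gamma}<+\infty$ and $\Re\lambda\leq x_0-1$ for all resonances.

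We first count the resonances. The seminorm $h\mapsto\sum_\lambda|\hat h(\lambda)|$ is finite and lower semicontinuous on the Fr\'echet space of smooth functions supported in $[t_0/2,t_0]$. By the Banach--Steinhaus theorem, it is bounded by $C\|h\|_{\CC^{n}}$ for some $n$. Apply this to $h(t)=h_0(t)e^{-i\omega t}$, where $\omega\in\R$ and $h_0\geq0$ is fixed and non-zero. If $|\Im\lambda-\omega|\leq1$, then $\Re\hat h(\lambda)\geq C^{-1}e^{t_0\Re\lambda}$. Hence
\[
\sum_{|\Im\lambda-\omega|\leq1}e^{t_0\Re\lambda}\leq C(1+|\omega|)^{n}.
\]
With $N=n+2$, it follows that
\begin{equation}\label{eqcountbis}
\sum_\lambda e^{t_0\Re\lambda}|\lambda-x_0|^{-N}<+\infty.
\end{equation}

Next, for $h$ supported in $[t_0,+\infty[$, let $\|h\|_*$ be the norm of $e^{x_0t}h(t)$ in the Sobolev space $W^{N,1}(\R)$. We have
\[
|\hat h(\lambda)|\leq Ce^{t_0\Re\lambda}|\lambda-x_0|^{-N}\|h\|_*\quad\textup{and}\quad|h(T_\gamma)|\leq Ce^{-x_0T_\gamma}\|h\|_*.
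\]
So \eqref{eqtf} extends by density to $h(t)=\max(t-t_0,0)^Ne^{-z(t-t_0)}$, for $\Re z>x_0$. Since $d_g'/d_g=\sum_\gamma c_\gamma e^{-zT_\gamma}$, this gives
\[
\sum_\lambda\frac{N!\,e^{t_0\lambda}}{(z-\lambda)^{N+1}}=(-\partial_z)^N\Big(e^{t_0z}\frac{d_g'(z)}{d_g(z)}\Big).
\]
Integrating $N$ times, we find a polynomial $P$ such that
\[
e^{t_0z}\frac{d_g'(z)}{d_g(z)}=P(z)+\sum_\lambda\frac{e^{t_0\lambda}}{z-\lambda}\Big(\frac{z-x_0}{\lambda-x_0}\Big)^N.
\]
By \eqref{eqcountbis}, the series converges locally uniformly away from the resonances, and the identity holds on $\C$.

Let $u=\log|d_g|$, so that $|\nabla u|=|d_g'/d_g|$. The integral of $|z-\lambda|^{-1}$ over $\{|z|\leq R\}$ is at most $2\pi R$. So for $R\geq1$, the $L^1$ norm of $\nabla u$ on this disc is at most $CR^Ce^{t_0R}$. By Poincar\'e's inequality, $u$ satisfies a bound of the same form. The sub-mean value inequality on unit discs then gives $u(z)\leq C(1+|z|)^Ce^{t_0|z|}$, and $t_0<\eta$.
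\end{proof}

\begin{thebibliography}{99}

\bibitem{BT} V. Baladi and M. Tsujii, Dynamical determinants and spectrum for hyperbolic diffeomorphisms, \emph{Contemp. Math.} 469 (2008).

\bibitem{BN} O. F. Bandtlow and F. Naud, Lower bounds for the Ruelle spectrum of analytic expanding circle maps, \emph{Ergodic Theory Dynam. Systems} 39 (2019).

\bibitem{BW} R. Bowen and P. Walters, Expansive one-parameter flows, \emph{J. Differential Equations} 12 (1972).

\bibitem{BL} O. Butterley and C. Liverani, Smooth Anosov flows: correlation spectra and stability, \emph{J. Mod. Dyn.} 1 (2007).

\bibitem{DG} S. Dyatlov and C. Guillarmou, Pollicott--Ruelle resonances for open systems, \emph{Ann. Henri Poincar\'e} 17 (2016).

\bibitem{DZ} S. Dyatlov and M. Zworski, Dynamical zeta functions for Anosov flows via microlocal analysis, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49 (2016).

\bibitem{FRS} F. Faure, N. Roy and J. Sj\"ostrand, Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances, \emph{Open Math. J.} 1 (2008).

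\bibitem{FS} F. Faure and J. Sj\"ostrand, Upper bound on the density of Ruelle resonances for Anosov flows, \emph{Comm. Math. Phys.} 308 (2011).

\bibitem{Fried} D. Fried, Meromorphic zeta functions for analytic flows, \emph{Comm. Math. Phys.} 174 (1995).

\bibitem{GLP} P. Giulietti, C. Liverani and M. Pollicott, Anosov flows and dynamical zeta functions, \emph{Ann. of Math.} 178 (2013).

\bibitem{GGK} I. Gohberg, S. Goldberg and N. Krupnik, \emph{Traces and determinants of linear operators}, Birkh\"auser, 2000.

\bibitem{GBJ} Y. Guedes Bonthonneau and M. J\'ez\'equel, \emph{FBI transform in Gevrey classes and Anosov flows}, Ast\'erisque 456; arXiv:2001.03610.

\bibitem{J1} M. J\'ez\'equel, Local and global trace formulae for smooth hyperbolic diffeomorphisms, \emph{J. Spectr. Theory} 10 (2020).

\bibitem{J2} M. J\'ez\'equel, Global trace formula for ultra-differentiable Anosov flows, \emph{Comm. Math. Phys.} (2021); arXiv:1901.09576.

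\bibitem{J3} M. J\'ez\'equel, Transfer operators for ultradifferentiable expanding maps of the circle, arXiv:1906.04144.

\bibitem{J4} M. J\'ez\'equel, Bound on the number of Ruelle resonances for Gevrey hyperbolic flows, arXiv:2604.13702.

\bibitem{JT} L. Jin and Z. Tao, Counting Pollicott--Ruelle resonances for Axiom A flows, \emph{Comm. Math. Phys.} (2025).

\bibitem{JZ} L. Jin and M. Zworski, A local trace formula for Anosov flows, with an appendix by F. Naud, arXiv:1411.6177.

\bibitem{Kom} H. Komatsu, The implicit function theorem for ultradifferentiable mappings, \emph{Proc. Japan Acad. Ser. A} 55 (1979).

\bibitem{KMR} A. Kriegl, P. W. Michor and A. Rainer, The convenient setting for non-quasianalytic Denjoy--Carleman differentiable mappings, \emph{J. Funct. Anal.} 256 (2009).

\bibitem{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque 187--188 (1990).

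\bibitem{Rugh} H. H. Rugh, Generalized Fredholm determinants and Selberg zeta functions for Axiom A dynamical systems, \emph{Ergodic Theory Dynam. Systems} 16 (1996).

\bibitem{SBJ} J. Slipantschuk, O. F. Bandtlow and W. Just, Complete spectral data for analytic Anosov maps of the torus, \emph{Nonlinearity} 30 (2017).

\end{thebibliography}

\end{document}
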